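# $\mathbb Z/2$-harmonic spinors for an open set of Hölder parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-degenerate $\mathbb Z/2$-harmonic spinor on a closed 3-manifold has deformation index $-1$, and it has been expected that a generic metric and $SU(2)$-connection admit no $\mathbb Z/2$-harmonic spinor at all. This paper shows that the expectation fails in Hölder classes of arbitrarily high order. On every closed oriented 3-manifold and for every $k\ge1$, there is a non-empty open set of pairs consisting of a $C^{k+1,1/6}$ metric and a $C^{k,1/6}$ connection, each of which admits a $\mathbb Z/2$-harmonic spinor. Its zero locus is a $C^1$ embedded circle, and it is non-degenerate except at one point. The $C^\infty$ case remains open.

## 1. Introduction and Main theorem

Fix a closed, connected, oriented 3-manifold $M$, a spin structure with spinor bundle $S$, and an $SU(2)$-bundle $E$. Consider the spaces
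$$
\begin{aligned}
\mathcal X&=\{\text{Riemannian metrics on } M \text{ of class } C^{k+1,\alpha}\},\\
\mathcal A&=\{\text{connections on } E \text{ of class } C^{k,\alpha}\},\\
\mathcal P^{k,\alpha}&=\mathcal X\times\mathcal A .
\end{aligned}
$$
Each $p\in\mathcal P^{k,\alpha}$ defines a Dirac operator $D_p$ on the real rank 4 bundle $\mathcal S=\mathrm{Re}(S\otimes E)$.

A *$\mathbb Z/2$-eigenspinor* consists of a proper closed set $Z\subset M$, a Euclidean line bundle $\mathcal I$ on $M-Z$, and a section $\psi$ of $\mathcal S\otimes\mathcal I$ with $D_p\psi=\lambda\psi$. One requires that $\nabla\psi\in L^2$ and that $|\psi|$ extends to a Hölder continuous function with zero locus $Z$. It is *harmonic* if $\lambda=0$. It is *non-degenerate* if $Z$ is a link and $|\psi|\ge c\,\mathrm{dist}(\cdot,Z)^{1/2}$ near $Z$.

These objects were introduced by Taubes [14]. By a theorem of Haydys and Walpuski [6], they account for all non-compactness of the Seiberg–Witten equation with two spinors. The known definition of the count of solutions of that equation therefore assumes that they are absent [4]. The expectation, which goes back to Haydys and Walpuski, is that they occur only in codimension one, so that a generic $p$ has none; see [13, Remark 1.3] and the introduction of [4]. The main evidence is Takahashi's Kuranishi structure and index theorem [12], [13]. Parker's version [9], which allows the connection to vary, reads as follows.

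**Theorem 1.1** (Takahashi, Parker). *Let $\psi$ be a non-degenerate $\mathbb Z/2$-harmonic spinor for a smooth parameter, branched along a smooth link and unique up to scale for its $(Z,\mathcal I)$. Near $\psi$, the universal moduli space of smoothly branched solutions projects onto a set of parameters with a Kuranishi chart of virtual codimension one.*

Later work treats the index problem along graphs [5], gluing to monopoles [10], rectifiability of $Z$ [16], and smoothness of the branch set near points of frequency $\frac12$ [8]. Very irregular $\mathbb Z/2$-harmonic 1-forms are known for specially chosen metrics [3]. These results leave open whether the index $-1$ governs the whole moduli space, including its degenerate points. The main theorem of this paper says that in Hölder classes it does not.

**Theorem 1.2.** *Let $k\ge1$ and $q\ge6$ be integers, and let $\alpha=1/q$. There are a non-empty open set $\mathcal U\subset\mathcal P^{k,\alpha}$, a number $\lambda_0>0$ and a point $o\in M$ with the following property. For every $p\in\mathcal U$ and every $\lambda\in(-\lambda_0,\lambda_0)$, there is a $\mathbb Z/2$-eigenspinor $(Z,\mathcal I,\psi)$ with eigenvalue $\lambda$ such that*

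*a). $Z$ is a $C^{1,\alpha}$ embedded unknot through $o$, and $\mathcal I$ has monodromy $-1$ around it;*

*b). $|\psi|$ is comparable to $\varrho^{1/2}\big(\varrho+\mathrm{dist}(\cdot,o)^{1+\alpha}\big)^{q(k+1)}$, where $\varrho=\mathrm{dist}(\cdot,Z)$.*

*In particular, every $p\in\mathcal U$ admits a $\mathbb Z/2$-harmonic spinor.*

**Remark 1.3.** Generic non-existence and generic non-degeneracy thus both fail in $\mathcal P^{k,\alpha}$, and the $\mathbb Z/2$-spectrum can contain an interval. The centre of $\mathcal U$ is a smooth metric together with a connection which is smooth away from $o$. No small perturbation of it, smooth or not, removes all $\mathbb Z/2$-harmonic spinors.

Smooth parameters are not dense in $\mathcal P^{k,\alpha}$, so the theorem does not settle the conjecture in its usual $C^\infty$ form. It does exclude any proof of that conjecture which would apply to all sufficiently regular Hölder classes. The construction uses the connection, so the untwisted operator of [13] is not covered.

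Here is the idea. We start from a spinor which vanishes to high order at $o$. When its branch curve is moved to the graph of a function $\eta$, the Dirac equation becomes, to leading order,
$$b\bar\eta+H(\eta^N)=\text{a given function},$$
where $H$ is the Hilbert transform. The linearization of this equation is a form of Takahashi's operator $\mathcal T_{d^\pm}$. The equation has folds, so it can have two nearby solutions.

We build a connection with many such folds at every dyadic distance from $o$. A perturbation of the parameter creates finitely many obstructions. By choosing one of the two solutions at each fold of a given scale, we move the obstructions to the next scale while keeping their normalized size bounded. In the limit they disappear.

The use of infinitely many binary choices to fill an interval of critical values is due to Kupka [7]; a recent instance in sub-Riemannian geometry is [15]. The covering argument which makes the construction stable is the one behind the blenders of Bonatti and Díaz [1]. As in [17], where 1-forms are treated by another method, we work in Banach spaces and need no Nash–Moser theorem.

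Section 2 sets up the equation. Section 3 constructs the connection and reduces Theorem 1.2 to an inductive step, which is proved in Section 4. Two auxiliary propositions are proved in the appendix.

## 2. Preliminary: The equation near a degenerate point

### 2.1. The model operator

Put
$$N=q(k+1)+1,\quad K=1+\alpha,\quad L=K(N-1)=N+k,\quad \nu=KN-\tfrac12,\quad \beta_j=\tbinom{j-1/2}{j}.$$
Then $N\alpha=k+1+\alpha$, and $[\nu,\nu+\alpha]$ does not meet $\mathbb Z+\frac12$. We write $s_n=2^{-n}$, and $\langle\cdot,\cdot\rangle$ denotes the real $L^2$ product.

Let $x=(t,z)\in\mathbb R\times\mathbb C$ and $z=re^{i\theta}$. The model operator is
$$D=-i\begin{pmatrix}\partial_t&2\partial_z\\ 2\partial_{\bar z}&-\partial_t\end{pmatrix},$$
acting on pairs $U=(U^+,U^-)$ which change sign around the axis. On the exterior of a tube, the boundary term in $\langle DU,V\rangle-\langle U,DV\rangle$ is
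$$\mathrm{Re}\int dt\oint\big(U^+\overline{V^-}-\overline{U^-}V^+\big)\,dz.\tag{2.1}$$

We recall what separation of variables gives (see [12], [9], [11]). *Mode $m$* consists of the sections with angular dependence $(e^{i(m-1/2)\theta},e^{i(m+1/2)\theta})$. If $U$ and $DU$ are locally $L^2$, then the sum of the non-zero modes of $U$ is locally $L^2_1$.

Write mode $0$ as $(c^+z^{-1/2},c^-\bar z^{-1/2})$. On it, $D$ is the Cauchy–Riemann system
$$-i(\partial_tc^++\partial_rc^-,\ \partial_rc^+-\partial_tc^-)$$
in the half plane $r>0$. Let $c^\pm(U)$ denote the boundary values. The condition $c^+(U)=0$ is elliptic and self-adjoint. The decaying solution $Pc$ with $c^+(Pc)=c$ is given by
$$(c^+,c^-)(t,r)=\frac1\pi\int\frac{(r,\ t'-t)}{(t-t')^2+r^2}\,c(t')\,dt',\qquad\text{so that } c^-(Pc)=-Hc.\tag{2.2}$$

In spherical coordinates, $D$ with the condition $c^+=0$ is a unitary factor times $\partial_{|x|}-\mathcal L/|x|$. Here $\mathcal L$ is self-adjoint with compact resolvent, and its eigensections are the homogeneous solutions. They are found by Schwarz reflection for $m=0$ and from Gegenbauer polynomials for $m\ne0$.

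For each $m\in\mathbb Z$ and $j\ge0$ there is, up to a complex factor, one solution $\varphi_{m,j}$ of mode $m$ and degree
$$\gamma=|m|-\tfrac12+j .$$
Its leading term on the axis is $(t^jz^{m-1/2},0)$ for $m\ge1$ and $(0,t^j\bar z^{|m|-1/2})$ for $m\le0$. The remaining homogeneous solutions are the Kelvin transforms $\kappa_{m,j}=\text{const}\cdot|x|^{-3-2\gamma}\,x\cdot\varphi_{m,j}$, of degree $-2-\gamma$. We normalize them so that
$$\kappa_{m,j}=O(r^{|m|+1/2})+t^{-2|m|-1-j}\begin{cases}(z^{m-1/2},0),&m\ge1,\\ (0,\bar z^{|m|-1/2}),&m\le0.\end{cases}\tag{2.3}$$

Let $[U]_s$ be the $L^2$ mean of $U$ over $s/2<|x|<s$. Variation of constants in the eigenbasis of $\mathcal L$ gives the following.

**Proposition 2.1.** *Let $\mu\notin\mathbb Z+\frac12$. Consider the problem $DU=f$, $c^+(U)=0$ away from the origin.*

*a). If $[f]_s\le s^{\mu-1}$ for all $s>0$, there is a unique solution with $[U]_s\le Cs^\mu$.*

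*b). If a solution on the unit ball has $[U]_s\le s^{-5/4}$ and $[f]_s\le s^{\mu-1}$, then there are bounded coefficients $a_{m,j}$ with $[U-\sum_{\gamma<\mu}a_{m,j}\varphi_{m,j}]_s\le Cs^\mu$.*

*c). Let $f$ have compact support away from $0$, and let $U$ be given by a) with $\mu=-\frac54$. Then $[U]_s=O(s^{-3/2})$ at infinity, and $a_{m,j}$ is a non-zero multiple of the Hermitian product of $f$ with $\kappa_{m,j}$.*

### 2.2. The background spinor

Clifford multiplication identifies $T^*M\otimes\mathfrak{su}(E)$ with the trace-free symmetric endomorphisms of $\mathcal S$. So any such endomorphism $\mathbf B$ can be added to the Dirac operator by changing the connection. Where $\psi\neq0$, the equation $\mathbf B\psi=f$ has a solution given by a smooth formula which is linear in $f$, odd in $\psi$, and homogeneous of degree $-1$ in $\psi$.

Let $\Sigma$ be an unknot, and let $\mathcal I$ have monodromy $-1$ around it. Choose a smooth metric $g_0$ for which a tube about $\Sigma$ is the flat product of $\mathbb R/2\pi\mathbb Z$ and a disc. Choose a connection which is flat on the tube, with holonomy $\pm1$ chosen so that the Dirac operator on $\mathcal S\otimes\mathcal I$ is $D$ there. Let $o=(0,0)$, and put
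$$b(t)=\big(-i(e^{it}-1)\big)^L,\qquad \psi_0=(z^{N-1/2},0).$$
Let $\psi_1$ be the solution of mode $-1$, given by Bessel functions, with
$$\psi_1=(0,\,2\beta_Nb\,\bar z^{1/2})+O(r^{3/2}).$$
At $o$ it equals $2\beta_N\varphi_{-1,L}$ plus terms of higher degree.

The sum $\psi_0+\psi_1$ has no zeros for small $r>0$. Indeed, its second component is non-zero when $r/|t|$ is small, and otherwise $\psi_0$ dominates. Since $4>3$, it extends from a thinner tube to a section $\psi_*$ with no zeros on $M-\Sigma$. Change the connection outside that tube so that the resulting operator $D_*$ satisfies $D_*\psi_*=0$. From now on "the tube" means the thinner one.

With the condition $c^+=0$, the operator $D_*$ is self-adjoint with compact resolvent. We may assume that
$$\ker D_*=\mathbb R\psi_*.$$
To see this, let $\psi$ be an independent element of the kernel. It is not a function multiple of $\psi_*$ on any ball, because the function would be constant and unique continuation would apply. So there is $\mathbf B$, supported outside the tube, with $\mathbf B\psi_*=0$ and $\langle\mathbf B\psi,\psi\rangle\ne0$. Adding a small multiple of $\mathbf B$ lowers the dimension of the kernel.

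Fix a smooth $f_*$, supported outside the tube, with $\langle f_*,\psi_*\rangle=1$. Fix also a cut-off $\chi$ on $M-\{o\}$, supported in the tube and equal to $1$ near $\Sigma-\{o\}$. Near $o$ we take $\chi$ homogeneous of degree $0$ and supported in $r\le|t|/2$.

### 2.3. Function spaces and the linear problem

Let $\mathbb N=\{0,1,\dots\}$, and define two spaces of $\mathbb C^2$-valued functions of $z$:

- $\mathcal H^1$ consists of the $r^{1/2}w(\theta)$ with $w\in C^{1,\alpha}$ and Fourier frequencies in $\pm(\frac12-2\mathbb N)$;
- $\mathcal H^0$ consists of the $r^{-1/2}w(\theta)$ with $w\in C^{\alpha}$ and Fourier frequencies in $\pm(\frac12+2\mathbb N)$.

We have $2\partial_{\bar z}(r^{1/2}e^{i\mu\theta})=(\frac12-\mu)r^{-1/2}e^{i(\mu+1)\theta}$. Hence $\partial_{\bar z}$ maps $\mathcal H^1$ onto $\mathcal H^0$ with a bounded right inverse, and so does $\partial_z$.

For $j=0,1$, a section $u$ belongs to $X^j$ if it is $C^{j,\alpha}$ away from $\Sigma$ and has a leading term in the following sense. There is a $C^\alpha$ map $t\mapsto u_t\in\mathcal H^j$ such that, on the ball of radius $r/2$ about $(t,z)$, the scale-invariant $C^{j,\alpha}$ norm of $u-u_t$ is $O(r^{j-1/2+\alpha})$. The norm of $X^j$ is the sum of the best constants. Every first order operator with $C^\alpha$ coefficients maps $X^1$ boundedly to $X^0$.

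Cover $M-\{o\}$ by the annuli $A_s=\{s/2<|x|<4s\}$, for small dyadic $s$, and by one further region which is counted as $s=1$. We measure four kinds of objects:

| object | local norm | weight |
|---|---|---|
| displacement $\eta$ of $\Sigma$ | $C^{1,\alpha}$ | $K$ |
| boundary value $c$ on $\Sigma$ | $C^{1,\alpha}$ | $KN$ |
| spinor $u$ | $X^1$ | $\nu$ |
| source $f$ | $X^0$ | $\nu-1$ |

Let $|\cdot|_s$ be the local norm on $A_s$, after dilating $A_s$ to unit size, divided by $s^{\text{weight}}$. Estimates on $A_s$ may involve the adjacent regions. If $c^\pm(U)\neq0$, the norm of $U$ means the sum of the norms of $c^\pm(U)$ and of $U-\chi\,(c^+z^{-1/2},c^-\bar z^{-1/2})$. Put
$$\|\cdot\|=\sup_s|\cdot|_s,\qquad \|\cdot\|_n=\sup_s\frac{|\cdot|_s}{\omega_n(s)},\qquad \omega_n(s)=\min\Big\{\Big(\frac s{s_n}\Big)^{\alpha},\Big(\frac s{s_n}\Big)^{-\nu-5/4}\Big\}.$$
For functions on $\Sigma$, the norm $\|\cdot\|_{n,-1}$ is defined in the same way from the Sobolev norm $L^2_{-1}$.

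**Proposition 2.2.** *Suppose that $U\in L^2$, $DU\in X^0$ and $c^+(U)\in C^{1,\alpha}$ on a region. Then on smaller regions $c^-(U)\in C^{1,\alpha}$ and $U-(c^+z^{-1/2},c^-\bar z^{-1/2})\in X^1$, with the corresponding estimates.*

The proof is in the appendix.

Let $J=\{(m,j):\gamma<\nu\}$, a finite set, and let $\Omega=\{1<|x|<2,\ r>t>0\}$. The $\kappa_{m,j}$ are linearly independent on $\Omega$. Choose a complex space $\mathbb V_0\subset C_c^\infty(\Omega)$ which is dual to the span of the $\kappa_{m,j}$ with $(m,j)\in J$. Let $\mathbb V_n$ be its dilate to scale $s_n$.

Take a dyadic partition of unity $\chi'_j$ on $\Sigma-\{o\}$, and dyadic cut-offs $\chi_j''(t,r)$ equal to $1$ near the support of $\chi_j'$. Put
$$P_0=\sum\chi''_jP\chi'_j,\qquad H_0=\sum\chi''_jH\chi'_j.$$

**Proposition 2.3.** *For large $n$, the problem*
$$D_*U=f+y+\tau f_*,\qquad c^+(U)=c,\qquad\langle U,f_*\rangle=0$$
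*has a unique solution $(U,y,\tau)$ with $y\in\mathbb V_{n+1}$, $\tau\in\mathbb R$ and*
$$\|U-P_0c\|_n+\|y\|_n+\|\tau f_*\|_n\le C(\|f\|_n+\|c\|_{n,-1}).$$
*The constant $C$ is independent of $n$. Consequently $\|U\|_n\le C(\|f\|_n+\|c\|_n)$, and*
$$c^-(U)=-H_0c+\mathsf S_n(c,f),\qquad\|\mathsf S_n(c,f)\|_n\le C(\|f\|_n+\|c\|_{n,-1}).\tag{2.4}$$
*The same holds if the exponent $\alpha$ in $\omega_n$ is replaced by $0$. It also holds for $D$ on $\mathbb R^3$, with $n=0$ and without $f_*$.*

*Proof.* The kernel (2.2) is smooth on the support of $d\chi_j''$, so $\|DP_0c\|_n\le C\|c\|_{n,-1}$. We may therefore assume that $c=0$ and $\|f\|_n\le1$.

Solve near $o$ by Proposition 2.1 a) with $\mu=-\frac54$, cut off, and remove the remaining error by the Fredholm alternative for $D_*$. This gives a unique solution $(U,\tau)$ with $y=0$ and $[U]_s\le Cs_n^{\nu}(s/s_n)^{-5/4}$.

On the ball of radius $s_n$, apply part b) with $\mu=\nu+\alpha$, or with $\mu=\nu$ for the modified weight. It gives the required bound, except for the finite sum $\sum_Ja_{m,j}\varphi_{m,j}$.

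For a source $y\in\mathbb V_{n+1}$, the rescaled solution differs from the flat one by $O(s_n^{1/4})$, by part c). So the map $y\mapsto(a_{m,j})_J$ is uniformly invertible for large $n$, and exactly one $y$ cancels the finite sum. Proposition 2.2 converts the mean bounds into the stated ones. ∎

### 2.4. The nonlinear problem

Let $\hat{\mathbf B}$ be a smooth trace-free symmetric endomorphism with compact support in $1<|x|<2$. For a large integer $n_0$, put
$$\mathbf B=\sum_{n\ge n_0}s_n^{k+\alpha}\,\hat{\mathbf B}(x/s_n).\tag{2.5}$$
This is of class $C^{k,\alpha}$.

A formally self-adjoint first order operator $\mathfrak D$ is called *$\delta$-close* if $\mathfrak D-D_*-\mathbf B$ has the following two properties. Its leading coefficients vanish at $o$ and have $C^{k+1,\alpha}$ norm at most $\delta$. Its zeroth order coefficient has $C^{k,\alpha}$ norm at most $\delta$.

Near $o$, Taylor's theorem gives
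$$\mathfrak D=D+\mathbf B+Q+R,$$
where $Q$ has polynomial coefficients. On the dilated annulus $A_s$, put $\rho=s^\alpha$. Relative to $D$, we have $Q=O(\delta s)$ and $\mathbf B=O(\rho^N)$ there, and $R=O(\delta\rho^N)$ in $C^{1,\alpha}$.

We first adapt $\psi_0$ to $Q$. Consider the monomials $t^az^\mu\bar z^j$ and their conjugates, where $a,j\in\mathbb N$ and $\mu\in\mathbb Z+\frac12$. Call $\mu+j$ the *order* of such a monomial. Each monomial spinor is $D$ of a finite sum of monomials of higher order: integrate in $z$ or $\bar z$, and repeat on the error caused by $\partial_t$. Working degree by degree, we add to $\psi_0$ finitely many monomials of order at least $N-\frac12$, with coefficients $O(\delta)$, and cut them off away from $o$. The result is $\psi_0^Q$. We stop when all monomials of $(D+Q)\psi_0^Q$ have degree at least $(N-\frac32)+(k+2)$. They have order at least $N-\frac32$.

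For a displacement $\eta$, put $\Phi(t,z)=(t,z+\chi\eta(t))$. Let $v^j\psi$ denote the $j$-th derivative of $\psi$ in the $z$-plane, evaluated on $(\chi\eta,\dots,\chi\eta)$. Define
$$\phi=\sum_{j<N}\frac1{j!}v^j\psi_0^Q+\psi_1+u$$
in the tube, and $\phi=\psi_*+u$ outside it. Then $\psi=\phi\circ\Phi^{-1}$ is branched along the graph of $\eta$. Put
$$F(\eta,u)=(\mathfrak D\psi)\circ\Phi,\qquad U(\eta,u)=u-\frac1{N!}v^N\psi_0-v\psi_1.$$
Direct differentiation gives
$$c^+(U)=-\beta_N\eta^N,\qquad c^-(U)=-\beta_Nb\bar\eta.\tag{2.6}$$
Conversely, every $U$ of finite norm with these boundary values comes from some $u\in X^1$.

**Proposition 2.4.** *Write $F=D_*U+\mathbf B\psi_0+\mathcal E$, and consider the set where $|\eta|_s+|u|_s\le C'\min(1,s_{n_0}/s)$ for all $s$. On this set $|\mathcal E|_s\le C(s^\alpha+\delta)$. The Lipschitz constant of $\mathcal E$ for the norms $|\cdot|_s$ tends to $0$, uniformly in $s$, as $n_0\to\infty$ and $\delta\to0$. A change of size $\delta'$ in $\mathfrak D$ changes $F$ by $O(\delta')$ in $\|\cdot\|$.*

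*Proof.* Dilate $A_s$ to unit size and divide spinors by $s^{N-1/2}$. Then $\eta=O(\rho)$, $\psi_1=O(\rho^{N-1})$ and $u=O(\rho^N)$.

The pull-back of $D+Q$ by $\Phi$ depends smoothly on $\eta\in C^{1,\alpha}$, as an operator from $X^1$ to $X^0$. Also $v^j\psi_0^Q\in X^1$ for $j<N$. So this operator, applied to the first sum in $\phi$, is a smooth $X^0$-valued function of $(\eta,Q)$.

Its Taylor coefficients in $\eta$ can be computed pointwise off $\Sigma$. There the sum equals $\psi_0^Q\circ\Phi-\frac1{N!}v^N\psi^Q_0+O(\eta^{N+1})$. The terms of degree less than $N$ are therefore those of $((D+Q)\psi_0^Q)\circ\Phi$, which are $O(\delta s^{k+2})$. The term of degree $N$ is $-\frac1{N!}Dv^N\psi_0+O(\delta\rho^N)$.

In the same way, $\psi_1$ contributes $-Dv\psi_1$ and $u$ contributes $Du$. The operators $\mathbf B$ and $R$ have $C^{1,\alpha}$ coefficients, so their pull-backs are Lipschitz in $\eta$. They contribute $\mathbf B\psi_0$. All errors are $O((\rho+\delta)\rho^N)$, and so are their Lipschitz constants in $(\eta/\rho,u/\rho^N)$. The dependence on $(Q,R)$ is Lipschitz with constant $O(\rho^N)$.

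This proves the claims for small $s$. On each of the finitely many remaining regions, $(\eta,u)\to0$ as $n_0\to\infty$. For $\delta=0$ we have $F(0,0)=0$ there, and the derivative of $F$ at $(0,0)$ is $D_*(u-v\psi_1)$. So $\mathcal E$ vanishes to second order there, and the claims follow. ∎

We write $\Delta$ for the difference between the values of a quantity at $(\eta',u')$ and at $(\eta,u)$. Put
$$\mathcal R(\eta)=b\bar\eta+H_0(\eta^N).$$
By (2.4) and (2.6), the problem
$$\Delta F=y'-f+\tau''f_*,\qquad y'\in\mathbb V_{n+1},\qquad \langle\Delta u,f_*\rangle=0\tag{2.7}$$
reduces to
$$\Delta\mathcal R=\mathsf S_n\big(\Delta(\eta^N),\,(f+\Delta\mathcal E)/\beta_N\big),\tag{2.8}$$
with $\Delta U$, $y'$ and $\tau''$ given by Proposition 2.3.

Finally, we adapt the $\kappa_{m,j}$ to $Q$.

**Proposition 2.5.** *Let $\kappa=c\kappa_{m,j}$ with $|c|=1$, and let $d'=\min(|m|+1,N)$. There is a section $\kappa^Q$ near $o$ which satisfies the following on the dilated $A_s$, after division by $s^{-2-\gamma}$:*

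*a). $|\kappa^Q-\kappa|\le Cs^{1/2}$ everywhere, and $|\kappa^Q-\kappa|\le C\rho^{|m|+1/2}$ where $r$ is comparable to $\rho$;*

*b). $|(D+Q)\kappa^Q|\le C\rho^{d'+1/2}r^{-3/2}$;*

*c). $|\kappa^Q|+r|\nabla\kappa^Q|\le Cr^{1/2}$ if $m\ne0$, and $\kappa^Q=\kappa$ if $m=0$.*

*Proof.* If $d'<q$, take $\kappa^Q=\kappa$ and use $s=\rho^q$. Otherwise $|m|\ge5$.

Let $\mathcal C_\mu$ be the span of the functions $|x|^\sigma(\log|x|)^at^jz^{\mu'}$ with $\mu'\ge\mu$, and of their conjugates. The components of $\kappa$ lie in $\mathcal C_{|m|-1/2}$. A derivative, or multiplication by a coordinate, lowers $\mu$ by at most $1$.

The Laplacian maps $\mathcal C_\mu$ onto itself. Indeed, it sends $|x|^\sigma t^jz^{\mu'}$ to
$$\sigma(\sigma+1+2j+2\mu')|x|^{\sigma-2}t^jz^{\mu'}+j(j-1)|x|^\sigma t^{j-2}z^{\mu'}.$$
Surjectivity follows by induction on $j$ and differentiation in $\sigma$.

Since $-D^2$ is the Laplacian, we can solve $(D+Q)\kappa^Q=0$ degree by degree. The correction of relative degree $e$ lies in $\mathcal C_{|m|-1/2-3e}$. Keep the corrections with $e\le d'/q$. For these, $|m|-\frac12-3e>0$ because $q\ge6$. Up to logarithms, each has size $s^er^{|m|-1/2-3e}$. The remaining error has relative degree at least $(d'+1)/q$. The three estimates follow. ∎

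## 3. Construction of the connection

### 3.1. Switches

Let $\mathcal B$ be the space of functions $h:\mathbb R\to\mathbb C$ with
$$\|h\|_{\mathcal B}^2=\sum_{j\in\mathbb Z}\|h\|^2_{C^{1,\alpha}[j,j+2]}<\infty.$$
It is an algebra contained in $L^2$. The operator $H$ is bounded on it, as one sees by splitting its kernel at distance $1$. Put
$$\mathsf P(h,h')=\frac{h'^{N+1}-h^{N+1}}{N+1}-\frac{h^N+h'^N}2\,(h'-h).$$
This is the error in the trapezoid rule for $h^N$. It is divisible by $(h'-h)^3$, with leading term $-\frac{N(N-1)}{12}h^{N-2}(h'-h)^3$.

**Proposition 3.1.** *There are $h_\pm$ in the closure of $C_c^\infty$ in $\mathcal B$ such that*

*a). $\bar h_++H(h_+^N)=\bar h_-+H(h_-^N)$;*

*b). the operators $w\mapsto\bar w+H(Nh_\pm^{N-1}w)$ are invertible on $\mathcal B$;*

*c). $\int(h_+^N-h_-^N)\ne0$ and $\mathrm{Im}\int\mathsf P(h_-,h_+)\ne0$.*

The proof is in the appendix. These properties are preserved when both functions are multiplied by $e^{2\pi i/(N+1)}$. A *switch* is one of the four ordered pairs $(h,h')$ obtained from $(h_-,h_+)$ by applying this rotation or not, and by reversing the order or not. To *flip* a switch is to replace $h$ by $h'$.

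We need two more ingredients, whose purpose is to let the flips influence all the obstructions. The first is a small non-zero real function $a\in C_c^\infty(\frac32,2)$. How small it must be depends only on $h_\pm$ and on the constant in Proposition 2.3. Put $\eta_a=t^K\sum_na(t/s_n)$.

The second is the trace-free symmetric endomorphism
$$\hat{\mathbf B}_1(\psi^+,\psi^-)=(0,\ \vartheta\,\overline{\psi^-}),\qquad\vartheta=\textstyle\sum_e\vartheta_e .$$
It annihilates $\psi_0$. The $\vartheta_e$ are finitely many bump functions on small balls in $\Omega$, whose images in the $(t,r)$-plane are disjoint discs. We choose them so that the functionals
$$\kappa\mapsto\int\bar\vartheta_e\,\bar z^{-1/2}\kappa^-\tag{3.1}$$
separate the span of the $\kappa_{m,j}$ with $(m,j)\in J$. This is possible: if $\kappa^-=0$ on $\Omega$, then $\kappa^-\equiv0$ by analyticity, so $\partial_t\kappa^+=0$, and $\kappa=0$ by decay. Let $\mathbf B_1$ be the corresponding sum (2.5).

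### 3.2. The limit problem

To each $c\kappa_{m,j}$ with $|m|<N$ we attach an integer $l$ and a monomial $\mathsf p$:
$$
\begin{aligned}
l&=m+1,&\mathsf p&=2\pi i\beta_N\beta_m\frac{c}{m+1}\,t^{L-2m-1-j}&&(m\ge1),\\
l&=N+|m|,&\mathsf p&=-2\pi i\beta_N\beta_{|m|}\frac{N\bar c}{N+|m|}\,t^{-2|m|-1-j}&&(m\le0).
\end{aligned}\tag{3.2}
$$
Distinct values of $m$ give distinct values of $l$, except that $m=0$ and $m=N-1$ both give $l=N$.

The *test sections* are the $c\kappa_{m,j}$ with $(m,j)\in J$ and $c\in\{1,i\}$, with one modification. For $m=N-1$ we use
$$c\,\kappa_{N-1,j}+\bar c\,\frac{\beta_{N-1}}N\,\kappa_{0,\,N+j-k-2}.\tag{3.3}$$
The second index belongs to $J$, and the two monomials $\mathsf p$ cancel. We give (3.3) the value of $\gamma$ of its first term.

The *level* of a test section is $d=|m|$ if $-N<m<N-1$, and $d=N$ otherwise. Let $\mathbb Y$ be the real vector space with one coordinate for each test section and one further coordinate, labelled $*$.

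For the rest of this subsection we work on $\mathbb R^3$, and the sums defining $\eta_a$ and $\mathbf B_1$ run over all $n\in\mathbb Z$. Let $y\in\mathbb V_0$, and let switches $(h_i,h_i')$ be given at points $t_i\in(1,\frac32)$. The *limit problem* asks for $(\xi,W,y')$, with $y'\in\mathbb V_1$, such that
$$
\begin{gathered}
DW=y'-y,\qquad c^+(W)=-\beta_N\mathsf m_N,\qquad c^-(W)=-\beta_Nt^L\bar\xi,\\
\text{where}\quad\mathsf m_l=l\eta_a^{l-1}\xi+\sum_it_i^{Kl}\Big(\int h_i'^{\,l}-h_i^l\Big)\delta_{t_i}\qquad(l\ge2).
\end{gathered}\tag{3.4}
$$
Since $a$ is small, Proposition 2.3 and a Neumann series give a unique solution for which $\|\xi\|_{0,-1}$ and $\|W-P_0c^+(W)\|_0$ are finite.

Define $\Theta\in\mathbb Y$ by
$$\Theta_\kappa=\begin{cases}\mathrm{Re}\int\mathsf p\,\mathsf m_l,&d<N,\\ \langle W,\mathbf B_1c\kappa_{m,j}\rangle,&d=N,\end{cases}\qquad\Theta_*=-4\pi\beta_N^2\sum_it_i^{2KN}\,\mathrm{Im}\int\mathsf P(h_i,h'_i).$$
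Scale $s$ contributes $O(s^{\nu-\gamma+\alpha d}\omega_0(s))$ to $\Theta_\kappa$. This is summable, because
$$\sum_ss^{\nu-\gamma+\alpha e}\,\omega_n(s)\le Cs_n^{\nu-\gamma+\alpha e}\qquad\text{for }0\le e\le|m|+1.\tag{3.5}$$
Indeed, $\gamma<\nu$ and $\alpha(|m|+1)<\gamma+\frac54$.

By linearity, $\Theta$ is the sum of a linear function of $y$ and of one vector $V(t_i,h_i,h_i')$ for each switch. This vector is continuous in $t_i$, and it changes sign when the switch is reversed.

**Proposition 3.2.** *The vectors $V(t_0,h,h')$, for $t_0\in(1,\frac32)$ and the four switches, span $\mathbb Y$.*

*Proof.* A linear functional on $\mathbb Y$, evaluated at $\Theta$, has the form
$$\mathrm{Re}\sum_{l=2}^{2N-1}\int\mathsf p_l\,\mathsf m_l+\langle W,\mathbf B_1\kappa\rangle+c_*\Theta_*.$$
Here the $\mathsf p_l$ are Laurent polynomials, and $\kappa$ lies in the span of the $\kappa_{m,j}$. Suppose that the functional annihilates every $V$. We must show that all $\mathsf p_l$, $\kappa$ and $c_*$ vanish.

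Let $W[c]$ be the flat solution from Proposition 2.3 with $f=0$ and $c^+=-\beta_Nc$. Write $c^-(W[c])=-\beta_NGc$, and put $\mathsf ac=N\eta_a^{N-1}t^{-L}\overline{Gc}$. For a single switch,
$$\mathsf m_N=(1-\mathsf a)^{-1}(\mu\delta_{t_0}),\qquad \mu=t_0^{KN}\textstyle\int(h'^N-h^N).$$

Consider the bounded functional
$$\Xi(c)=\mathrm{Re}\int\mathsf p_Nc+\mathrm{Re}\sum_{l\ne N}\int l\,\mathsf p_l\,\eta_a^{l-1}t^{-L}\overline{Gc}+\langle W[c],\mathbf B_1\kappa\rangle .$$
By duality, $\Xi((1-\mathsf a)^{-1}c)=\mathrm{Re}\int\Psi c$ for a function $\Psi$ which is locally $L^2_1$. The hypothesis says that
$$\mathrm{Re}\big(\mu\Psi(t_0)\big)+\mathrm{Re}\sum_{l\ne N}\mathsf p_l(t_0)\,t_0^{Kl}\int(h'^{\,l}-h^l)+c_*\Theta_*=0.\tag{3.6}$$
By Proposition 3.1 c), two of the switches have values of $\mu$ which are independent over $\mathbb R$. So on $(1,\frac32)$ the function $\Psi$ is a finite linear combination of powers of $t_0$. In particular, this restriction of $\Psi$ extends holomorphically to the right half plane.

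On the other hand, $\mathrm{Re}\int\Psi c=\Xi(c)+\mathrm{Re}\int\Psi\,\mathsf ac$. Taking $c$ to be a multiple of $\delta_{t_0}$ gives
$$
\begin{gathered}
\Psi(t_0)=\mathsf p_N(t_0)+\int\varpi\,G\delta_{t_0}+\sum_ns_n^{k+\alpha}\int\bar\vartheta(x/s_n)\,W[\delta_{t_0}]^-\,\kappa^-,\\
\text{where}\quad t^L\bar\varpi=N\Psi\eta_a^{N-1}+\sum_{l\ne N}l\,\mathsf p_l\,\eta_a^{l-1}.
\end{gathered}\tag{3.7}
$$

Now $-W[\delta_{t_0}]/\beta_N$ is $P\delta_{t_0}$ plus a finite sum $\sum t_0^{-j-1}W_j$, where the $W_j$ are fixed and the sum cancels the Taylor terms of $P\delta_{t_0}$ at the origin. With $\zeta=t+ir$, formula (2.2) gives
$$(P\delta_{t_0})^-=\frac{\bar z^{-1/2}}{2\pi}\Big(\frac1{t_0-\zeta}+\frac1{t_0-\bar\zeta}\Big).$$
The cancellation and the weighted bounds at $0$ and $\infty$ persist for complex $t_0$. So the right side of (3.7) is holomorphic in the right half plane, outside the support of $\eta_a$, the dilated discs and their reflections. This set is connected. Hence the right side extends holomorphically over the removed sets.

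Integrating around one disc shows that the corresponding functional (3.1) vanishes on $\kappa$. So $\kappa=0$. The jump across the real axis is a non-zero multiple of $\varpi$. So $\varpi=0$, and therefore $\Psi=\mathsf p_N$.

It follows that $\sum_ll\,\mathsf p_l\,\eta_a^{l-1}=0$. If $\mathsf p_l$ were the first non-zero coefficient, it would vanish to infinite order at an endpoint of a component of $\{a\neq0\}$. That is impossible for a Laurent polynomial. Thus all $\mathsf p_l$ vanish. Finally, (3.6) and Proposition 3.1 c) give $c_*=0$. ∎

For $Y\in\mathbb Y$, let $y(Y)\in\mathbb V_0$ be determined as follows. Its products with the test sections of level $0$ are the corresponding coordinates of $Y$, and it is orthogonal to the $c\kappa_{m,j}$ with $(m,j)\in J$ and $m\ne0$. Let $\mathsf AY$ be the value of $\Theta$ for $y=y(Y)$ and no switches. Let $\Gamma$ be the diagonal matrix with entries $2^{\nu-\gamma+\alpha d}$ and, for the coordinate $*$, $2^{2\nu+2}$.

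Choose a basis $\{V_e\}$ of $\mathbb Y$ among the vectors $V$, and put $R_0=2+\sum|\Gamma V_e|$. For $|Y|\le R_0$, the coefficients of $Y+\mathsf AY$ in this basis are bounded by some integer $m_0$. Take $m_0$ copies of the switch giving $V_e$ and $m_0$ copies of its reverse, and move them slightly to distinct points $t_i$. From now on $(t_i,h_i,h_i')$ denotes this finite family. Rounding the coefficients to integers gives the covering property:

*For every $|Y|\le R_0$ there is a subfamily $T'$ with*
$$\Big|\Gamma\Big(Y+\mathsf AY+\sum_{i\in T'}V(t_i,h_i,h'_i)\Big)\Big|\le R_0-1.\tag{3.8}$$

### 3.3. The inductive step and the proof of Theorem 1.2

The remaining constants are chosen in this order: $\ell$ small, $\Lambda$ large, $n_0$ large and $\delta$ small, and finally $n_1$ large. We always assume $s_{n_0}\le\ell$. Constants written $C(\ell)$ do not depend on the later choices. On $M$, the sums defining $\eta_a$ and $\mathbf B_1$ run over $n\ge n_0$.

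For each profile $h$, choose a smooth $h^{(\ell)}$ supported in $[-\ell^{-1/2},\ell^{-1/2}]$, with $h^{(\ell)}\to h$ in $\mathcal B$ as $\ell\to0$. Put
$$\eta^\emptyset=\eta_a+t^K\sum_{n\ge n_0}\sum_ih_i^{(\ell)}\Big(\frac{t/s_n-t_i}\ell\Big).$$
For a set $T$ of pairs $(n,i)$, let $\eta^T$ be obtained by flipping those switches.

Define $\|\cdot\|_\ell$ and $\|\cdot\|_{n,\ell}$ like $\|\cdot\|$ and $\|\cdot\|_n$, using as local norm the $\mathcal B$ norm in the variable $t/(\ell s)$. For fixed $\ell$ they are equivalent to the old norms. Uniformly in $\ell$,
$$\|\cdot\|_{n,\ell}\le C\ell^{-1/2}\|\cdot\|_n,\qquad\|\cdot\|_{n,-1}\le C\ell^{1/2}\|\cdot\|_{n,\ell}.\tag{3.9}$$

Let $\hat\eta$ be the part of $\eta^\emptyset$ belonging to one scale, rescaled to $n=0$. By Borel's lemma there is a section $\hat U$ of mode $0$, compactly supported in $1<|x|<2$, with boundary values $-\beta_N(\hat\eta^N,t^L\bar{\hat\eta})$, and such that $D\hat U$ vanishes to infinite order on the axis. So the equation $\hat{\mathbf B}_0\psi_0=-D\hat U$ has a smooth compactly supported solution $\hat{\mathbf B}_0$. In (2.5) we take
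$$\hat{\mathbf B}=\hat{\mathbf B}_0+\Lambda\hat{\mathbf B}_1 .$$

Let $u^\emptyset$ be the sum over $n\ge n_0$ of the dilates, with weight $\nu$, of $\hat U+\frac1{N!}v^N\psi_0+2\beta_Nv\varphi_{-1,L}$, where $v$ is formed from $\hat\eta$. The terms of order $-\frac12$ cancel, so $u^\emptyset\in X^1$. For $\mathfrak D=D_*+\mathbf B$, Proposition 2.4 gives
$$\|F(\eta^\emptyset,u^\emptyset)\|_{n_0}\to0\qquad\text{as }n_0\to\infty.\tag{3.10}$$

Put $\Omega_n(s)=\min(1,s_{n_0}/s)+\sum_{n_0\le j<n}\omega_j(s)$. This is at most $C\min(1,s_{n_0}/s)$. The next definition involves constants $C_1=C_1(\ell)$ and $C_2$, and a function $\varepsilon(\ell)\to0$. They are specified in Section 4.1.

**Definition 3.3.** A *state of stage $n$* is a tuple $(\eta,u,y,\tau)$, with $y\in\mathbb V_n$, which satisfies the following.

a). $F(\eta,u)=y+\tau f_*$ and $\langle u,f_*\rangle=0$.

b). For all $s$,
$$|\eta-\eta^\emptyset|_s+|u-u^\emptyset|_s\le C_1\Omega_n(s),\qquad |\mathcal R(\eta)-\mathcal R(\eta^\emptyset)|_s\le C_2\ell\,\Omega_n(s).$$

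c). $\|\eta-\eta^T\|_\ell\le\varepsilon(\ell)$ for some set $T$ of switches at scales larger than $s_n$.

d). $|Y|\le R_0$, where $Y\in\mathbb Y$ is given by
$$Y_\kappa=\frac{\langle y,\kappa^Q\rangle}{\ell\,\Lambda_\kappa\,s_n^{\nu-\gamma+\alpha d}},\qquad Y_*=\frac{\tau+\langle y,\psi\rangle}{\ell\,s_n^{2\nu+2}}.$$
Here $\Lambda_\kappa=\Lambda$ for level $N$, and $\Lambda_\kappa=1$ otherwise. For (3.3), $\kappa^Q$ is formed term by term.

By d) and Proposition 2.5, $y/\ell$ rescaled to unit size equals $y(Y)+o(1)$ as $n\to\infty$. In particular $\|y\|_n\le C\ell$ for large $n$.

**Proposition 3.4.** *The constants can be chosen so that, for every $\delta$-close $\mathfrak D$ and every $n\ge n_1$, each state of stage $n$ is followed by a state of stage $n+1$ with $\|\Delta\eta\|_n+\|\Delta u\|_n\le C_1$. Once $\ell$ and $\Lambda$ are fixed, there is a $\delta$ which works for all large $n_0$.*

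*Proof of Theorem 1.2.* First take $\mathfrak D=D_*+\mathbf B$. By (3.10) and the last statement of Proposition 4.2 below, a small correction of $(\eta^\emptyset,u^\emptyset)$ solves $F=y+\tau f_*$ with $y\in\mathbb V_{n_0+1}$. The correction and the right side tend to $0$ in $\|\cdot\|_{n_0}$ as $n_0\to\infty$.

On the support of the right side, $\Phi$ is the identity. After rescaling, $|\psi|$ is bounded below there, and $\psi$ has uniform $C^{k+1}$ bounds by interior regularity. Solve $\mathbf B_2\psi=-y-\tau f_*$. Then $\mathbf B_2$ is smooth, and its $C^{k,\alpha}$ norm is less than $\delta/2$ for large $n_0$. Let $p_0$ be the parameter with metric $g_0$ and operator $D_*+\mathbf B+\mathbf B_2$. For $p_0$ we have an exact solution of $F=0$.

Now let $(p,\lambda)$ be within $\delta'$ of $(p_0,0)$. Pull back by a diffeomorphism which is $O(\delta')$-close to the identity and linear near $o$, so that the metric agrees with $g_0$ at $o$. This changes $\mathbf B$ by $O(\delta')$ in $C^{k,\alpha}$, because $\hat{\mathbf B}$ is smooth. Identify the spinor bundles as in [2], and conjugate by the square root of the ratio of the volume forms. Then $D_p-\lambda$ becomes a $\delta$-close operator at distance $O(\delta')$ from $D_{p_0}$.

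For this operator, the exact solution above has $\|F\|=O(\delta')$. Apply the last statement of Proposition 4.2 with $n=n_1-1$ and the modified weight. If $\delta'$ is small in terms of all the other constants, the result is a state of stage $n_1$.

Proposition 3.4 now gives states $(\eta_n,u_n,y_n,\tau_n)$ for all $n\ge n_1$. Since $\sum_n\omega_n(s)<\infty$, the pairs $(\eta_n,u_n)$ converge on each $A_s$. The supports of the $y_n$ shrink to $o$, and the bound on $Y_*$ gives $\tau_n\to0$. So the limit satisfies $F(\eta,u)=0$.

Since $\|\eta\|<\infty$, the graph of $\eta$ is a $C^{1,\alpha}$ curve, and it is isotopic to $\Sigma$. On the dilated $A_s$ with $s$ small, $\phi$ is dominated by $z^{N-1/2}$ where $r\ge C\rho$. Where $r\le C\rho$, both $|\phi|$ and $|\phi^-|$ are comparable to $\rho^{N-1}r^{1/2}$. On the remaining regions, $\phi$ is close to $\psi_*$ in $X^1$. This proves a) and b). The $X^1$ bounds also show that $|\psi|$ is Hölder continuous and that $\nabla\psi\in L^2$. ∎

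## 4. Proof of Proposition 3.4

### 4.1. Flipping the switches of one scale

**Proposition 4.1.** *Let $G=-H_0+\mathsf S_n(\cdot,0)$. For small $\ell$, the operator*
$$\xi\mapsto b\bar\xi-G\big(N(\eta^T)^{N-1}\xi\big)$$
*is invertible for $\|\cdot\|_{n,\ell}$, uniformly in $\ell$, $n$ and $T$. The same holds for $\|\cdot\|_\ell$ with $G=-H_0$.*

*Proof.* By (2.4) and (3.9), $G$ is uniformly bounded. In the variable $\xi'=b\bar\xi$, the operator is $1-G\mathsf a$, where $\mathsf a\xi'=N(\eta^T)^{N-1}\overline{\xi'/b}$.

Up to an operator of small norm, we may drop $\eta_a$ and replace $\mathsf a$ by a sum $\sum\mathsf a_i$ over all switches at all scales. Here $\mathsf a_i$ is conjugation followed by multiplication by $Nh^{N-1}$, cut off to a fixed large interval in the variable of that switch. Let $\chi_i$ be cut-offs with $\chi_i\mathsf a_i=\mathsf a_i$ and with supports of comparable length.

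Since $1-AB$ and $1-BA$ are invertible together, it suffices to invert $1-(\sum\mathsf a_i)G(\sum\chi_i)$. Let $\xi'$ have norm $1$. Then $\chi_i\xi'$ has normalized $L^1$ norm $O(\ell)$. So the last operator equals $1+\sum\mathsf a_iH\chi_i+O(\ell)$.

Each $1+\mathsf a_iH\chi_i$ is invertible by Proposition 3.1 b), and the operators $\mathsf a_iH\chi_i$ act on disjoint intervals. For small $\ell$, the resulting bound is independent of the number of switches. Hence so is the smallness required of $a$. ∎

**Proposition 4.2.** *Let $(\eta,u)$ satisfy b) and c) of Definition 3.3 for some $n\ge n_0$. Let $\|f\|_n\le C\ell$, and let $T'$ be a set of switches of scale $s_n$. Then (2.7) has a solution which satisfies b) and c) at stage $n+1$ for $T\cup T'$. It obeys*
$$\|\Delta\eta\|_n+\|\Delta u\|_n\le C_1,\qquad \|y'\|_n+\|\Delta(\eta^l)\|_{n,-1}\le C\ell\quad(1\le l<2N),\tag{4.1}$$
*where $\eta^l$ is given the weight $Kl$.*

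*If $T'=\emptyset$, all increments are at most $C(\ell)\|f\|_n$. This statement also holds for the modified weight of Proposition 2.3.*

*Proof.* Replace $\Delta\mathcal E$ in (2.8) by a given source $e$ with $\|e\|_n\le\ell^2$. In this proof, $o(1)$ refers to $\ell\to0$.

By Proposition 3.1 a), flipping switches changes $\mathcal R(\eta^T)$ by $o(1)$ in $\|\cdot\|_\ell$, and only at scales comparable to theirs. Put $\xi^0=\eta^{T\cup T'}-\eta^T$. The function $(\eta^T+\xi^0)^N-(\eta^T)^N$ has normalized $L^1$ norm $O(\ell)$. So by c), (2.4) and (3.9), $\xi^0$ solves (2.8) up to $o(1)$ in $\|\cdot\|_{n,\ell}$.

The equation is polynomial, with uniformly bounded derivatives. Proposition 4.1 and the contraction principle give a solution
$$\Delta\eta=\xi,\qquad\|\xi-\xi^0\|_{n,\ell}=o(1).\tag{4.2}$$
Proposition 2.3 then gives $\Delta u$, and the first bound in (4.1). This defines $C_1$.

The solution is Lipschitz in $e$, with constant $C(\ell)$. By Proposition 2.4, the map $e\mapsto\Delta\mathcal E$ is a contraction of the ball $\|e\|_n\le\ell^2$ when $n_0$ is large and $\delta$ is small. Its fixed point solves (2.7). If $T'=\emptyset$, then $\xi^0=0$ is an exact solution for $f=0$. This gives the last statement.

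For $l\ge2$, write
$$\Delta(\eta^l)=l\eta_a^{l-1}\xi+\mathsf r_l .$$
Every monomial of $\mathsf r_l$ contains $\xi$ and a second factor equal to $\xi$ or to $\eta-\eta_a$. On $A_s$, these factors have normalized $L^2$ norms $O(\ell^{1/2}\omega_n(s))$ and $O(\ell^{1/2})$. So $\mathsf r_l$ has normalized $L^1$ norm $O(\ell\,\omega_n(s))$.

Equation (2.8) now reads $b\bar\xi=G(N\eta_a^{N-1}\xi)+O(\ell)$ in $\|\cdot\|_{n,-1}$. Since $a$ is small, $\|\xi\|_{n,-1}\le C\ell$. The rest of (4.1) follows, and so does $\|\Delta\mathcal R\|_n\le C_2\ell$, with $C_2$ independent of $\ell$. This gives b).

By b) and (3.9), $\|\mathcal R(\eta')-\mathcal R(\eta^{T\cup T'})\|_\ell$ is bounded by a quantity which tends to $0$ with $\ell$ and does not involve $\varepsilon(\ell)$. By (4.2), $\eta'$ lies in a fixed small neighbourhood of $\eta^{T\cup T'}$. On that neighbourhood $\mathcal R$ has a Lipschitz inverse, by the second part of Proposition 4.1. The resulting bound on $\|\eta'-\eta^{T\cup T'}\|_\ell$ defines $\varepsilon(\ell)$, and gives c). ∎

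**Proposition 4.3.** *Take $f=y\in\mathbb V_n$ in Proposition 4.2, and rescale $s_n$ to $1$. Let $\mathsf m_l$ and $W$ solve the limit problem for $(y/\ell,T')$. Then, as $\ell\to0$ and $n-n_0\to\infty$,*
$$\ell^{-1}\Delta(\eta^l)-\mathsf m_l\to0,\qquad\ell^{-1}\Delta U-W\to0.$$
*The first limit holds as distributions away from $0$, and the second holds locally uniformly off $\Sigma$. Both are uniform in the state.*

*Proof.* Take any sequence of such data. Pass to a subsequence along which $T'$ is fixed, $y/\ell$ converges, and the quantities bounded in (4.1) and in Proposition 2.3 converge weakly after division by $\ell$.

By c) and (4.2), replacing $(\eta,\xi)$ by $(\eta^T,\xi^0)$ changes $\mathsf r_l$ by $o(\ell)$ in $L^1$. So $\mathsf r_l/\ell$ converges to the sum of point masses in (3.4). Also $\Delta\mathcal E/\ell\to0$. Thus the limit solves (3.4), and the solution of (3.4) is unique. ∎

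### 4.2. Integration by parts

Take a state of stage $n$, and apply Proposition 4.2 with $f=y$. The map $\Phi$ is the identity on the supports of $y$, $y'$, $f_*$ and $\mathbf B_1$. So $\Delta\psi=\Delta U$ on these supports, and
$$\mathfrak D\psi=y+\tau f_*,\qquad \mathfrak D\psi'=y'+\tau'f_*.$$

Near the branch curve, $\psi$ is approximated by $(\sigma_\eta^+,\overline{\sigma_\eta^-})$, where
$$\sigma^+_\eta=\sum_{j<N}\tbinom{N-1/2}j\eta^j(z-\eta)^{N-1/2-j},\qquad\sigma_\eta^-=2\beta_N\bar b\,(z-\eta)^{1/2}.$$
We will use the identities
$$
\begin{gathered}
\partial_\eta\sigma^+_\eta=-\frac{N\beta_N\eta^{N-1}}{\sqrt{z-\eta}},\qquad\partial_\eta\sigma^-_\eta=-\frac{\beta_N\bar b}{\sqrt{z-\eta}},\\
\oint\frac{z^{m-1/2}}{\sqrt{z-\eta}}\,dz=2\pi i\beta_m\eta^m\quad(m\ge0).
\end{gathered}\tag{4.3}
$$

**Proposition 4.4.** *Let $\kappa=c\kappa_{m,j}$ with $(m,j)\in J$, and let $d'=\min(|m|+1,N)$. If $n$ is large in terms of $n_0$, then*
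$$\langle y'-y,\kappa^Q\rangle=\mathrm{Re}\int_{|t|<s_{n_0}}\mathsf p\,\Delta(\eta^l)\,dt+\Lambda\langle\Delta U,\mathbf B_1\kappa\rangle+O\big(C(\ell)\,s_n^{\nu-\gamma+\alpha d'}\big).$$
*The first term on the right is omitted if $|m|\ge N$.*

*Proof.* Apply Green's formula to $\Delta\psi$ and $\kappa^Q$ on the region
$$|x|<4s_{n_0},\qquad r>C_0|t|^K.$$
Here $C_0$ is chosen so that $|\eta|,|\eta'|\le\frac14C_0|t|^K$. There is no boundary term at $o$, because $\gamma<\nu$. Scales comparable to $s_{n_0}$, including the outer boundary, contribute $O(s_n^{\nu+5/4})$ with a constant independent of $n$. For large $n$ this is less than the stated error.

On the other annuli, use the units of the proofs of Propositions 2.4 and 2.5, and write $\omega=\omega_n(s)$. After composition with $\Phi^{-1}$, the first sum in $\phi$ is $\psi^Q_0$ minus a Taylor remainder of order $N$. The derivative of this remainder with respect to the value $\eta(t)$ is $O(\rho^{N-1}r^{-1/2})$. The same bound holds for $\psi_1\circ\Phi^{-1}$ and $u\circ\Phi^{-1}$. Hence, in the region,
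$$|\Delta\psi|\le C(\ell)\,\omega\rho^Nr^{-1/2}.$$
On the boundary tube, where $r$ is comparable to $\rho$, the same differentiation gives
$$\Delta\psi=\Delta(\sigma^+_\eta,\overline{\sigma_\eta^-})+O\big(C(\ell)\,\omega\rho^{N+1/2}\big).$$
Indeed, $u$, $\psi_0^Q-\psi_0$ and the higher terms of $\psi_1$ are all smaller than the main term by a factor $O(\rho)$.

The slope of the tube, the deviation of the symbol from that of $D$, and the deviation of $b$ from $t^L$ also cause relative errors $O(\rho)$. So does replacing $\kappa^Q$ by its leading term (2.3), by Proposition 2.5 a).

Insert the main terms in (2.1), and integrate (4.3) from $\eta$ to $\eta'$. The result is $\mathrm{Re}\int\mathsf p\,\Delta(\eta^l)\,dt$, with $\mathsf p$ and $l$ as in (3.2). The error is $O(\omega\rho^{N+|m|+1})$. If $|m|\ge N$, the whole boundary term is $O(\omega\rho^{2N})$.

The interior term is $\langle\Delta\psi,\mathfrak D\kappa^Q\rangle$. By Proposition 2.5:

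- $D+Q$ contributes $O(\omega\rho^{N+d'+1/2}|\log\rho|)$;
- $R$ and the part of $\mathbf B$ coming from $\hat{\mathbf B}_0$ contribute $O(\omega\rho^{2N})$, with an extra factor $|\log\rho|$ only when $m=0$;
- $\Lambda\mathbf B_1$ contributes the stated term, with error $O(\Lambda s^{1/2}\omega\rho^{2N})$.

We may assume that $\Lambda s_{n_0}^{1/2}\le1$. Then all errors are $O(C(\ell)\,\omega\rho^{N+d'})$. In the original units this is $C(\ell)\,\omega_n(s)\,s^{\nu-\gamma+\alpha d'}$. Now sum over $s$, using (3.5). ∎

The coordinate $Y_*$ requires a thinner tube.

**Proposition 4.5.** *We have*
$$\Delta\big(\tau+\langle y,\psi\rangle\big)=-4\pi\beta_N^2\,\mathrm{Im}\int_\Sigma\bar b\,\mathsf P(\eta,\eta')\,dt+O\big((\ell^2+C(\ell)s_n^\alpha)\,s_n^{2\nu+2}\big).$$

*Proof.* Since $\langle f_*,\psi\rangle=\langle f_*,\psi'\rangle=1$,
$$\langle\mathfrak D\psi',\psi\rangle-\langle\psi',\mathfrak D\psi\rangle=\Delta\big(\tau+\langle y,\psi\rangle\big)-\langle y+y',\Delta U\rangle.$$
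By (4.1) and Proposition 2.3, the last term is $O(\ell^2s_n^{2\nu+2})$.

Compute the left side by Green's formula outside the tube
$$|z-\eta(t)|=r_0(t),\qquad r_0=C(\ell)\,|t|^K\omega_n(|t|).$$
The constant is chosen so that $r_0\ge4|\Delta\eta|$. At scale $s$, the spinors $\psi$ and $\psi'$ have size $O(s^Lr_0^{1/2})$ on this tube. They differ from $(\sigma^+,\overline{\sigma^-})$, formed with $\eta$ and $\eta'$ respectively, by $O(s^{\alpha+L}r_0^{1/2})$. So the boundary term is
$$\mathrm{Re}\int dt\oint(\sigma^+_{\eta'}\sigma^-_\eta-\sigma^-_{\eta'}\sigma^+_\eta)\,dz,$$
with an error of at most
$$C(\ell)\sum_ss^{\alpha+2\nu+2}\,\omega_n(s)^2\le C(\ell)\,s_n^{\alpha+2\nu+2}.$$

The contour integral vanishes when $\eta'=\eta$. For large $z$ we have $\sigma_\eta^+=z^{N-1/2}-\beta_N\eta^Nz^{-1/2}+O(z^{-3/2})$. Together with (4.3), this shows that the derivative of the contour integral in $\eta'$ is
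$$2\pi i\beta_N^2\bar b\,\big(\eta'^N-\eta^N-N\eta'^{N-1}(\eta'-\eta)\big).$$
This equals $4\pi i\beta_N^2\bar b\,\partial_{\eta'}\mathsf P(\eta,\eta')$, which proves the formula. ∎

### 4.3. Conclusion

Given a state of stage $n$, choose $T'$ by (3.8), and apply Proposition 4.2 with $f=y$. This gives a), b) and c) at stage $n+1$. It remains to prove d) for the new vector $Y'$. We claim that
$$\Gamma^{-1}Y'-Y-\mathsf AY-\sum_{i\in T'}V(t_i,h_i,h_i')\tag{4.4}$$
can be made as small as we please.

*Levels $d<N$.* Here $d'=d+1$. After normalization, the error in Proposition 4.4 and the term containing $\Lambda$ are both $O(C(\ell)\Lambda s_n^\alpha)$. In the main term, scale $s$ contributes $O(\ell\,s^{\nu-\gamma+\alpha d}\omega_n(s))$, by (4.1). So Proposition 4.3 and (3.5) show that the normalized main term is $\Theta_\kappa+o(1)$.

*Level $N$.* If $|m|\ge N$, the first term in Proposition 4.4 is absent. For (3.3), the two first terms cancel. The value of $\gamma$ for the second summand of (3.3) is lower by $k+1=(N-1)\alpha$. So its error is also $O(C(\ell)s_n^{\nu-\gamma+\alpha N})$.

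The term containing $\Lambda$ for that summand is negligible. It gains a factor $s^{k+1}$ over the corresponding term for the first summand, and we may apply dominated convergence to (3.5). After normalization, the errors are therefore $C(\ell)/\Lambda$ plus terms which tend to $0$ as $n\to\infty$. The remaining term is $\Theta_\kappa+o(1)$, by Proposition 4.3 and (3.5).

*The coordinate $*$.* The polynomial $\mathsf P(\eta,\eta')$ is divisible by $(\Delta\eta)^2$. So c) and (4.2) allow us to replace $(\eta,\eta')$ by $(\eta^T,\eta^{T\cup T'})$ in Proposition 4.5, at a cost of $o(\ell\,s_n^{2\nu+2})$. The normalized result is $\Theta_*+o(1)+O(C(\ell)s_n^\alpha)$.

In all three cases, $o(1)$ tends to $0$ as $\ell\to0$ and $n-n_0\to\infty$. So we fix $\ell$ small, and then $\Lambda$ large. Next we take $n_0$ large and $\delta$ small, as Propositions 4.2 and 4.4 require. Finally we take $n_1$ large. Then $\Gamma$ applied to (4.4) has norm at most $1$, and (3.8) gives $|Y'|\le R_0$. This proves Proposition 3.4. ∎

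## 5. Appendix: Proofs of Propositions 2.2 and 3.1

*Proof of Proposition 2.2.* We have $D(c^+z^{-1/2},0)=-i(\partial_tc^+\,z^{-1/2},0)\in X^0$. So we may assume that $c^+(U)=0$. Then the non-zero modes of $U$ are $L^2_1$, and so are the functions $c^\pm(t,r)$ on the half plane. By Sobolev embedding, $[U]_s=O(s^{-5/4})$ about each point $x_0=(t_0,0)$.

Let $f=DU$. Choose $w_{t_0}\in\mathcal H^1$, depending linearly on $f_{t_0}$, with $Dw_{t_0}=f_{t_0}$. Since $|f-f_{t_0}|\le Cr^{-1/2}|x-x_0|^\alpha$, Proposition 2.1 b) applies to $U-w_{t_0}$ at $x_0$, with $\mu=\frac12+\alpha$. The homogeneous solutions of degrees $\pm\frac12$ are
$$(0,\bar z^{-1/2}),\quad(z^{1/2},0),\quad(0,\bar z^{1/2}),\quad\big(\bar z^{1/2},(t-t_0)\bar z^{-1/2}\big).$$
Hence, in the mean,
$$U=\big(0,\ (A(t_0)+A'(t_0)(t-t_0))\,\bar z^{-1/2}\big)+u_{t_0}+O(|x-x_0|^{1/2+\alpha}),$$
for some numbers $A(t_0)$, $A'(t_0)$ and some $u_{t_0}\in\mathcal H^1$.

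Compare the expansions at $t_0$ and $t_1$ on a ball of radius $2|t_0-t_1|$. Apart from $w_{t_0}-w_{t_1}$, their difference lies in the span of the four solutions above. It follows that $A\in C^{1,\alpha}$ with derivative $A'$, and that $t\mapsto u_t$ is $C^\alpha$. Clearly $A=c^-(U)$.

Finally, apply the interior Schauder estimate to the remainder on the ball of radius $r/2$ about $(t_0,z)$. This gives the bound required in the definition of $X^1$. ∎

*Proof of Proposition 3.1.* After applying $-H$, the map in question becomes $\mathcal F(h)=h^N-H\bar h$. Its derivative at $h_0\in C_c^\infty$ is
$$\mathcal Tw=Aw-H\bar w,\qquad A=Nh_0^{N-1}.$$
The composition of $\mathcal T$ with $w\mapsto\bar Aw+H\bar w$, in either order, is $1+|A|^2$ plus a compact commutator. So $\mathcal T$ is Fredholm, and scaling $A$ to zero shows that its index is $0$. It is symmetric for the form $\mathrm{Im}\int ww'$. We will find a fold point of $\mathcal F$.

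Let $f_1$ be the $(N-1)$-th power of a non-negative bump function, and let $I=\frac1\pi\int f_1$. For small $\epsilon>0$, put
$$f=(1+i\epsilon t)f_1,\qquad w=-H\bar f=-Hf_1+i\epsilon\,(tHf_1-I).$$
The function $w$ never meets the closed positive imaginary axis. We take $\arg w\in(-\frac{3\pi}2,\frac\pi2)$. Then $h_0=(f/Nw)^{1/(N-1)}$ is smooth and compactly supported, and $\mathcal Tw=0$.

Next we show that the kernel of $\mathcal T$ is $\mathbb Rw$. Let $\mathcal Tw'=0$ and $f'=Aw'$, so that $Hf'=-\bar w'$. Let $F_1,F_2,F_1',F_2'$ be the decaying holomorphic functions on the upper half plane whose real parts on the boundary are $\mathrm{Re}f$, $\mathrm{Im}f$, $\mathrm{Re}f'$, $\mathrm{Im}f'$. On the boundary, direct computation gives
$$F_1F_2'-F_2F_1'=(1+|A|^2)\,\mathrm{Im}(\bar ww').$$
The right side is real and the left side decays, so both vanish.

Thus $w'/w$ is real, and it is the boundary value of $F_1'/F_1=F_2'/F_2$. This quotient is holomorphic, because $\mathrm{Re}F_1>0$ in the open half plane. It is continuous up to the boundary, because $w\ne0$ prevents common zeros of $F_1$ and $F_2$. It is bounded, because $F_1\sim iI/\zeta$ at infinity. So it is constant, as claimed.

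With $e=1/(N-1)$, we have
$$\int h_0^{N-2}w^3=N^{e-1}\int f^{1-e}w^{2+e}.$$
As $\epsilon\to0$, the imaginary part of the last integral tends to
$$-\sin(\pi e)\int_{\{Hf_1>0\}}f_1^{1-e}|Hf_1|^{2+e}.$$
This is non-zero, since $Hf_1>0$ near the right end of the support of $f_1$. Fix $\epsilon$ so small that $\mathrm{Im}\int h_0^{N-2}w^3\neq0$. Then $\mathcal F''(h_0)(w,w)$ is not in the range of $\mathcal T$, so $h_0$ is a fold point.

Lyapunov–Schmidt reduction now gives, for small $\sigma>0$, points $h_\pm=h_0\pm\sigma w+O(\sigma^2)$ with the same image and with invertible derivatives. The reduction preserves the closure of $C_c^\infty$. This proves a) and b). Finally,
$$\int(h_+^N-h_-^N)=2\sigma\int f+O(\sigma^2),$$
$$\int\mathsf P(h_-,h_+)=-\tfrac23N(N-1)\,\sigma^3\int h_0^{N-2}w^3+O(\sigma^4).$$
Since $\mathrm{Re}\int f>0$, these two formulas give c). ∎
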